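\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A conservation law on Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

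\begin{abstract}
Every periodic direction of a Veech surface divides the area among cylinders, and every embedding $\sigma$ of the trace field turns this distribution of area into another one. We show that the moments comparing the two distributions do not depend on the direction, in all orders below $2/(1-\lambda_\sigma)$, where $\lambda_\sigma$ is the Lyapunov exponent of $\sigma$. This holds in every genus and every stratum, and the range is sharp. It complements real multiplication and the torsion condition by equations that link different cusps of a Teichm\"uller curve.

The proof rests on a closed formula for integrals of products of eigenforms in terms of the modular embedding. As an application, we show that in each genus only finitely many Teichm\"uller curves have a Galois conjugate Lyapunov exponent greater than $1/3$, the value taken by the Weierstra\ss{} curves.
\end{abstract}

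\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(X,\omega)$ be a compact Riemann surface of genus $g\ge2$ with a non-zero holomorphic $1$-form. It is a \emph{Veech surface} if the derivatives of its affine homeomorphisms form a lattice in $\SL_2(\R)$. Its $\SL_2(\R)$-orbit then projects to an algebraic curve in $\M_g$, called a \emph{Teichm\"uller curve}. The traces of the lattice generate a totally real number field $K$, the \emph{trace field}, and the curve is \emph{non-arithmetic} if $K\neq\Q$.

Non-arithmetic curves are scarce. The known ones include the Weierstra\ss{} curves \cite{Mc03a}, the Prym-Teichm\"uller curves \cite{Mc06a}, the curves of Veech and Bouw--M\"oller \cite{Ve,BoM}, and the series found in \cite{MMW,EMMW,Con}. Some of these are understood in great detail; for instance, Torres-Teigell and Zachhuber \cite{TZ} completed the topological description of the Prym-Teichm\"uller curves in genus three. The central problem is to decide which other curves can exist.

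Most classification results, such as \cite{Mc06b,BaM,BHM,Lee}, start from two theorems of M\"oller \cite{Mo06a,Mo06b}: a factor of the Jacobian has real multiplication by $K$, and the differences of the zeros of $\omega$ are torsion in this factor. Both are usually turned into equations on the stable curve over one cusp. In this paper we derive from them equations of another kind, which relate \emph{all} the cusps of a Teichm\"uller curve to one another.

To state them, fix a periodic direction on a Veech surface of area one. Let $C_1,\dots,C_N$ be its cylinders, with circumferences $c_i$ and areas $a_i$. The ratios $c_i/c_1$ lie in $K$ and the $a_i$ are totally positive elements of $K$. For an embedding $\sigma\colon K\to\R$ put
\[
x_\sigma(C_i)\coloneqq\sgn\bigl(\sigma(c_i/c_1)\bigr)\sqrt{\sigma(a_i)/a_i}\,.
\]
For a tuple $\bs=(\sigma_1,\dots,\sigma_k)$ of embeddings, repetitions allowed, the \emph{moment} of the direction is
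\[
m_{\bs}\coloneqq\sum_{i=1}^N a_i\,x_{\sigma_1}(C_i)\cdots x_{\sigma_k}(C_i).
\]
Renumbering the cylinders can only change its sign. Finally, each $\sigma$ determines a rank two summand of the cohomology of the fibres. We write $\lambda_\sigma$ for its non-negative Lyapunov exponent, normalised by $\lambda_{\mathrm{id}}=1$.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a Veech surface and $\bs=(\sigma_1,\dots,\sigma_k)$ a tuple of embeddings of its trace field. Suppose that
\[
(1-\lambda_{\sigma_1})+\dots+(1-\lambda_{\sigma_k})<2,
\]
or that $k=3$ and all zeros of $\omega$ are simple. Then $m_{\bs}^2$ is the same for all periodic directions of $(X,\omega)$.
\end{theorem}

For example, if $\lambda_\sigma>1/2$, then the number
\[
\sum_i\frac{\sigma(a_i)^2}{a_i}\in K
\]
is the same for every cylinder decomposition of the surface. The strict inequality in Theorem~\ref{thm:main} cannot be relaxed: in Section~\ref{sec:examples} we give surfaces of arbitrarily large genus for which the conclusion fails as soon as the sum equals $2$.

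The theorem is the boundary value of an identity on the whole curve. Write $\omega=\dd x+\ii\,\dd y$ and parametrise the Teichm\"uller disc by $\omega_\tau=\dd x+\tau\,\dd y$, $\tau\in\HH$. Let $\omega^\sigma_\tau$ be the eigenforms for real multiplication and $\varphi_\sigma\colon\HH\to\HH$ the components of the modular embedding, normalised as in Section~\ref{sec:eigenforms}.

\begin{theorem}\label{thm:identity}
Under the hypotheses of Theorem~\ref{thm:main}, for all $\tau\in\HH$,
\[
\left(\int_X\frac{\omega_\tau^{\sigma_1}}{\omega_\tau}\cdots\frac{\omega_\tau^{\sigma_k}}{\omega_\tau}\,\dd x\wedge\dd y\right)^{2}
=m_{\bs}^2\;\varphi_{\sigma_1}'(\tau)\cdots\varphi_{\sigma_k}'(\tau).
\]
In particular, if $\varphi_{\sigma_1}'\cdots\varphi_{\sigma_k}'$ has a zero of odd order, then $m_{\bs}=0$ in every periodic direction.
\end{theorem}

Our main application concerns infinite families. Eskin, Filip and Wright \cite{EFW} proved that each genus contains only finitely many Teichm\"uller curves with $[K:\Q]\ge3$. For quadratic $K$ this is false, and the infinite families have not been classified. They obey the following bound.

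\begin{theorem}\label{thm:finite}
For every $g$, only finitely many Teichm\"uller curves in $\M_g$ have an embedding $\sigma\neq\mathrm{id}$ with $\lambda_\sigma>1/3$.
\end{theorem}

The constant is optimal, since all non-arithmetic Weierstra\ss{} curves have $\lambda_\sigma=1/3$. The Prym-Teichm\"uller curves in genus three and four have $\lambda_\sigma=1/5$ and $1/7$, respectively \cite{Mo14}.

For large exponents, Theorem~\ref{thm:main} has two further consequences. A direction with few cylinders determines the distribution of $x_\sigma$ in all directions (Corollary~\ref{cor:rigid}). If $[K:\Q]=g$, the eigenforms multiply with structure constants that do not depend on the fibre (Corollary~\ref{cor:quadric}).

Let us compare this with earlier work. For $k=2$, Theorem~\ref{thm:identity} is the variational formula of Ahlfors and Rauch, which underlies Forni's study of Lyapunov exponents \cite{Fo}. Theorem~\ref{thm:main} then reduces to the orthogonality of the eigenspaces, familiar from \cite{Mc03b,BaM}. To our knowledge, the cases $k\ge3$ are new, and it is here that the torsion condition enters. The estimate of vanishing orders by Lyapunov exponents in Lemma~\ref{lem:order} is the argument of Chen--M\"oller \cite{CM} and Yu--Zuo \cite{YZ}. Total positivity of cylinder areas, and the idea of contradicting a restriction on areas by stretching cylinders, were recently used by Gottlieb Fenves \cite{GF}. A different finiteness theorem, for Teichm\"uller curves in a fixed non-arithmetic rank one orbit closure, is due to Lanneau, Nguyen and Wright \cite{LNW}.

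Our results are necessary conditions and fall short of a classification. Moreover, Theorem~\ref{thm:finite} relies on \cite{EMM,EFW} and is not effective. Theorems~\ref{thm:main} and~\ref{thm:identity} do not use those results.

Section~\ref{sec:eigenforms} collects the required facts about eigenforms. In Section~\ref{sec:moments} we show that the integral in Theorem~\ref{thm:identity} satisfies a first order differential equation, and in Section~\ref{sec:cusps} we evaluate it at the cusps. Theorem~\ref{thm:finite} is proved in Section~\ref{sec:finite}, and Section~\ref{sec:examples} contains examples.

\section{Eigenforms on Teichm\"uller curves}\label{sec:eigenforms}

In this section we fix notation and estimate the eigenforms near the zeros of $\omega$. Throughout, $(X,\omega)$ is a Veech surface with trace field $K$, and $\Sigma$ is the set of zeros of $\omega$.

\subsection*{Normalisation}
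After applying an element of $\GL_2^+(\R)$, all relative periods of $\omega=\dd x+\ii\,\dd y$ lie in $K+\ii K$, see \cite[\S9]{Mc03b}. The area then lies in $K$, and by rescaling $\dd x$ we may assume that it equals $1$. We call such a surface \emph{normalised}. The group $\SL_2(K)$ preserves this property and can make any periodic direction horizontal. The moments of a direction are unaffected by $\GL_2^+(\R)$, provided that areas are measured as fractions of the total area.

Let $\alpha,\beta\in H^1(X,K)$ be the classes of $\dd x$ and $\dd y$, and let $\alpha^\sigma,\beta^\sigma\in H^1(X,\R)$ be their images under an embedding $\sigma$. The intersection pairing satisfies $\langle\alpha^\sigma,\beta^\sigma\rangle=1$. For $\tau\in\HH$, we denote by $X_\tau$ the surface $X$ with the complex structure for which $\omega_\tau=\dd x+\tau\,\dd y$ is holomorphic. Thus all $X_\tau$ have the same underlying set, and a derivative $\partial_\tau$ is always taken at a fixed point of this set.

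\subsection*{Real multiplication and torsion}
We use M\"oller's theorems in the following form.

\begin{theorem}[M\"oller \cite{Mo06a,Mo06b}]\label{thm:moeller}
Let $(X,\omega)$ be a normalised Veech surface.
\begin{enumerate}
\item The planes $V_\sigma=\R\alpha^\sigma+\R\beta^\sigma$ are pairwise orthogonal, and each of them is a sub-Hodge structure of $H^1(X_\tau,\R)$ for every $\tau$.
\item The difference of any two points of $\Sigma$ is torsion in the quotient of the Jacobian of $X_\tau$ that corresponds to $\bigoplus_\sigma V_\sigma$.
\end{enumerate}
\end{theorem}

By (1) and the Riemann bilinear relations, there is a unique holomorphic $1$-form $\omega^\sigma_\tau$ on $X_\tau$ whose class has the shape
\[
[\omega_\tau^\sigma]=\alpha^\sigma+\varphi_\sigma(\tau)\,\beta^\sigma ,
\]
and $\varphi_\sigma(\tau)\in\HH$. Both $\omega_\tau^\sigma$ and $\varphi_\sigma(\tau)$ depend holomorphically on $\tau$. The maps $\varphi_\sigma$ form the \emph{modular embedding}, cf.\ \cite{MZ}.

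Now let $\gamma$ be a path with endpoints in $\Sigma$. By (2), a non-zero multiple of $\int_\gamma\omega^\sigma_\tau$ is an absolute period of $\omega_\tau^\sigma$. There are only countably many choices of multiple and cycle, so one choice works for all $\tau$. Hence
\begin{equation}\label{eq:periods}
\int_\gamma\omega_\tau^\sigma=A_\gamma+B_\gamma\,\varphi_\sigma(\tau)
\end{equation}
with constants $A_\gamma$, $B_\gamma$ that depend on $\sigma$ but not on $\tau$.

\subsection*{Vanishing orders}
Define
\[
s_\sigma(\tau,\cdot)\coloneqq\omega_\tau^\sigma/\omega_\tau .
\]
This is a holomorphic function on $X_\tau\setminus\Sigma$. The total space of the family has holomorphic coordinates $(\tau,x+\tau y)$ away from $\Sigma$, so $s_\sigma(\tau,p)$ is also holomorphic in $\tau$ for every fixed $p\in X\setminus\Sigma$.

Let $P$ be a zero of order $n$, and centre the flat coordinates at $P$. Then $\tau$ and $u=(x+\tau y)^{1/(n+1)}$ are holomorphic coordinates near $P$, and locally
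\[
\omega^\sigma_\tau=\dd Z_\sigma,\qquad Z_\sigma=\sum_{j\ge j_0}b_j(\tau)\,u^j ,
\]
where $j_0\ge1$ and $b_{j_0}$ is not identically zero. We call
\[
e_\sigma(P)\coloneqq\frac{j_0}{n+1}
\]
the \emph{exponent} of $\sigma$ at $P$. Let $\varrho$ be the distance to $P$ in $(X,\omega)$. Locally uniformly in $\tau$, the quantity $|x+\tau y|$ is comparable to $\varrho$. Therefore
\begin{equation}\label{eq:growth}
\partial_\tau^{\,l}Z_\sigma=O\bigl(\varrho^{\,e_\sigma(P)}\bigr),\qquad
\partial_\tau^{\,l}s_\sigma=O\bigl(\varrho^{\,e_\sigma(P)-1}\bigr)
\end{equation}
for $l=0$, and then for every $l$ by Cauchy's estimates in $\tau$.

\begin{lemma}\label{lem:order}
For every $P\in\Sigma$ we have $e_\sigma(P)\ge\lambda_\sigma$. If $P$ is a simple zero, then also $e_\sigma(P)\ge1/2$.
\end{lemma}

\begin{proof}
The second claim is just $j_0\ge1$. For the first, pass to a finite cover of the Teichm\"uller curve whose compactification $B$ carries a stable family $f\colon\mathcal X\to B$ in which the zeros are sections. The forms $\omega^\sigma_\tau$ span a line bundle $\LL_\sigma\subset f_*\omega_{\mathcal X/B}$, and
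\[
\lambda_\sigma=\deg\LL_\sigma/\deg\LL_{\mathrm{id}},\qquad\deg\LL_{\mathrm{id}}>0,
\]
by the Kontsevich--Zorich formula for rank two summands \cite{BoM}.

Let $\psi$ be the pullback of $\omega_{\mathcal X/B}$ along the section defined by $P$. A fibre over a cusp is obtained by making the cylinders of a periodic direction infinitely high. So also on these fibres $P$ is a smooth point and a zero of order exactly $n$. Taking the leading coefficient at $P$ thus gives an isomorphism $\LL_{\mathrm{id}}\cong\psi^{\otimes(n+1)}$. In the same way it gives a non-zero homomorphism $\LL_\sigma\to\psi^{\otimes j_0}$. Hence $\deg\LL_\sigma\le j_0\deg\psi=e_\sigma(P)\deg\LL_{\mathrm{id}}$.
\end{proof}

We say that a tuple $\bs=(\sigma_1,\dots,\sigma_k)$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\delta_P\coloneqq2-\sum_{j=1}^k\bigl(1-e_{\sigma_j}(P)\bigr)>0\qquad\text{for all }P\in\Sigma .
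\end{equation}
By Lemma~\ref{lem:order}, each hypothesis of Theorem~\ref{thm:main} implies admissibility. We will prove Theorems~\ref{thm:main} and~\ref{thm:identity} for all admissible tuples.

\section{Products of eigenforms}\label{sec:moments}

For an admissible tuple $\bs$, set
\[
M_{\bs}(\tau)\coloneqq\int_X s_{\sigma_1}(\tau,\cdot)\cdots s_{\sigma_k}(\tau,\cdot)\,\dd x\wedge\dd y .
\]
By \eqref{eq:growth}, the integrand and its derivatives in $\tau$ are $O(\varrho^{\delta_P-2})$ near $P$. The integral therefore converges absolutely, is holomorphic in $\tau$, and may be differentiated under the integral sign. None of the maps $\varphi_\sigma$ is constant, as Lemma~\ref{lem:phi} below will confirm. This section is devoted to the following statement.

\begin{prop}\label{prop:constant}
If $\bs$ is admissible, then the function
\[
I_{\bs}\coloneqq\frac{M_{\bs}^2}{\varphi'_{\sigma_1}\cdots\varphi'_{\sigma_k}}
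\]
is constant on $\HH$. Its value does not change if $(X,\omega)$ is replaced by its image under an element of $\SL_2(K)$.
\end{prop}

The idea is to apply the Picard--Fuchs operator of $V_\sigma$ to the form $\omega_\tau^\sigma$ itself, and not only to its class. The result is exact, and the torsion condition provides a primitive that vanishes at all zeros at once.

\begin{lemma}\label{lem:primitive}
Fix $\sigma$ and $\tau$. There is a smooth function $W$ on $X\setminus\Sigma$ such that $W=O(\varrho^{\,e_\sigma(P)})$ near every $P\in\Sigma$ and
\[
\omega_\tau\wedge\dd W=\bigl(2\varphi_\sigma'\,\partial_\tau s_\sigma-\varphi_\sigma''\,s_\sigma\bigr)\,\dd x\wedge\dd y .
\]
\end{lemma}

\begin{proof}
The operator $L=\varphi_\sigma'\,\partial_\tau^2-\varphi_\sigma''\,\partial_\tau$ annihilates $1$ and $\varphi_\sigma$. Since every $\omega^\sigma_\tau$ is a closed $1$-form on $X\setminus\Sigma$, so is $\theta\coloneqq L\,\omega^\sigma_\tau$. Near $P$ it has the primitive $LZ_\sigma$, which is $O(\varrho^{\,e_\sigma(P)})$ by \eqref{eq:growth} and hence tends to $0$ at $P$.

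By \eqref{eq:periods}, we have $\int_\gamma\theta=L\int_\gamma\omega^\sigma_\tau=0$ for every path $\gamma$ with endpoints in $\Sigma$, closed or not. Thus $\theta=\dd W$ for a single-valued function $W$ that tends to $0$ at every point of $\Sigma$. Near $P$ it must agree with $LZ_\sigma$, which gives the estimate.

Differentiating $\omega^\sigma_\tau=s_\sigma\,(\dd x+\tau\,\dd y)$, we find
\[
\partial_\tau\omega^\sigma_\tau=(\partial_\tau s_\sigma)\,\omega_\tau+s_\sigma\,\dd y,\qquad
\partial_\tau^2\omega^\sigma_\tau=(\partial_\tau^2s_\sigma)\,\omega_\tau+2(\partial_\tau s_\sigma)\,\dd y .
\]
The formula follows, because $\omega_\tau\wedge\dd y=\dd x\wedge\dd y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:constant}]
Fix $\tau$ and an index $j$. Let $W$ be the function of Lemma~\ref{lem:primitive} for $\sigma_j$, and put $F_j=\prod_{l\neq j}s_{\sigma_l}(\tau,\cdot)$. The form $F_j\,\omega_\tau$ is holomorphic on $X_\tau\setminus\Sigma$, hence closed, so that
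\[
F_j\,\omega_\tau\wedge\dd W=-\dd\bigl(WF_j\,\omega_\tau\bigr).
\]
We integrate this over the complement of the discs of radius $\varrho$ around the zeros. The boundary circle around $P$ has length $O(\varrho)$, and on it
\[
WF_j=O\Bigl(\varrho^{\,e_{\sigma_j}(P)+\sum_{l\ne j}(e_{\sigma_l}(P)-1)}\Bigr)=O\bigl(\varrho^{\,\delta_P-1}\bigr).
\]
Its contribution to Stokes' formula is therefore $O(\varrho^{\delta_P})$, which tends to $0$ by \eqref{eq:admissible}. With Lemma~\ref{lem:primitive} we obtain
\[
2\varphi_{\sigma_j}'\int_XF_j\,\partial_\tau s_{\sigma_j}\,\dd x\wedge\dd y=\varphi_{\sigma_j}''\,M_{\bs}.
\]
Dividing by $\varphi_{\sigma_j}'$ and summing over $j$ yields
\[
2M_{\bs}'=M_{\bs}\sum_{j=1}^k\frac{\varphi''_{\sigma_j}}{\varphi'_{\sigma_j}}\,,
\]
and hence $I_{\bs}'=0$.

Now replace $(\dd x,\dd y)$ by $(a\,\dd x+b\,\dd y,\;c\,\dd x+d\,\dd y)$, where $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(K)$, and mark the new objects with a tilde. Put $J=a+c\tilde\tau$ and $J_\sigma=\sigma(a)+\sigma(c)\tilde\varphi_\sigma(\tilde\tau)$. Comparing cohomology classes gives
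\[
\tilde\omega_{\tilde\tau}=J\,\omega_\tau,\qquad
\tilde\omega^\sigma_{\tilde\tau}=J_\sigma\,\omega^\sigma_\tau,\qquad
\tau=\frac{b+d\tilde\tau}{J},\qquad
\varphi_\sigma(\tau)=\frac{\sigma(b)+\sigma(d)\tilde\varphi_\sigma(\tilde\tau)}{J_\sigma}.
\]
Consequently $\tilde s_\sigma=(J_\sigma/J)\,s_\sigma$ and $\tilde\varphi_\sigma'=(J_\sigma/J)^2\,\varphi_\sigma'$. The area form is unchanged, so $\tilde I_{\bs}=I_{\bs}$.
\end{proof}

\begin{rem}\label{rem:pairs}
Every pair $(\sigma,\rho)$ is admissible. Since $s_\sigma s_\rho\,\dd x\wedge\dd y=\omega_\tau^\sigma\wedge\partial_\tau\omega_\tau^\rho$, the integral is a cup product:
\[
M_{(\sigma,\rho)}=\langle\alpha^\sigma+\varphi_\sigma\beta^\sigma,\ \varphi_\rho'\,\beta^\rho\rangle=
\begin{cases}\varphi_\sigma'&\text{if }\sigma=\rho,\\0&\text{otherwise.}\end{cases}
\]
This is the classical variational formula.
\end{rem}

\section{Values at the cusps}\label{sec:cusps}

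We now compute the constant $I_{\bs}$ by letting $\tau$ tend to a cusp.

\begin{prop}\label{prop:cusp}
Let $(X,\omega)$ be a normalised Veech surface whose horizontal direction is periodic. If $\bs$ is admissible, then $I_{\bs}=m_{\bs}^2$, where $m_{\bs}$ is the moment of the horizontal direction.
\end{prop}

Let $C_1,\dots,C_N$ be the horizontal cylinders. Their circumferences $c_i$ and heights $h_i$ lie in $K$, and their moduli are commensurable \cite{Ve}. We can thus write $h_i/c_i=n_i/w$ with positive integers $n_i$ and $w\in K$. As the total area is $1$,
\[
a_i=\frac{n_ic_i^2}{w},\qquad w=\sum_in_ic_i^2 .
\]
In particular, $w$ and the $a_i$ are totally positive. Put
\[
r_{\sigma,i}\coloneqq\frac{\sigma(c_i)}{c_i},\qquad\kappa_\sigma\coloneqq\frac{\sigma(w)}{w}=\sum_ia_i\,r_{\sigma,i}^2 .
\]
Then $\sigma(a_i)/a_i=r_{\sigma,i}^2/\kappa_\sigma$, so that
\begin{equation}\label{eq:x}
x_\sigma(C_i)=\sgn\bigl(\sigma(c_1)\bigr)\,r_{\sigma,i}/\sqrt{\kappa_\sigma}\,.
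\end{equation}
Moreover, $\sum_ia_ir_{\sigma,i}=\sum_ih_i\,\sigma(c_i)=\langle\alpha^\sigma,\beta\rangle$. Hence for $\sigma\neq\mathrm{id}$ we have
\begin{equation}\label{eq:meanvar}
\sum_ia_i\,x_\sigma(C_i)=0,\qquad\sum_ia_i\,x_\sigma(C_i)^2=1 .
\end{equation}

\begin{lemma}\label{lem:phi}
As $T\to\infty$, we have $\varphi_\sigma(\ii T)=\ii\kappa_\sigma T+O(1)$ and $\varphi_\sigma'(\ii T)\to\kappa_\sigma$.
\end{lemma}

\begin{proof}
The affine multitwist with derivative $\left(\begin{smallmatrix}1&w\\0&1\end{smallmatrix}\right)$ is an isomorphism $X_{\tau+w}\to X_\tau$. It pulls $(\alpha,\beta)$ back to $(\alpha+w\beta,\beta)$, and its action on cohomology is defined over $\Q$. Therefore $\varphi_\sigma(\tau+w)=\varphi_\sigma(\tau)+\sigma(w)$.

It follows that $\exp(2\pi\ii\varphi_\sigma/\sigma(w))$ is a bounded, nowhere vanishing holomorphic function of $q=\exp(2\pi\ii\tau/w)$ on the punctured unit disc, with winding number one. It thus extends with a simple zero at $q=0$. So $\varphi_\sigma(\tau)-\kappa_\sigma\tau$ is a holomorphic function of $q$ on the whole disc, which proves both claims.
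\end{proof}

\begin{lemma}\label{lem:limit}
If $\bs$ is admissible, then
\[
\lim_{T\to\infty}M_{\bs}(\ii T)=\sum_ia_i\,r_{\sigma_1,i}\cdots r_{\sigma_k,i}\,.
\]
\end{lemma}

\begin{proof}
We work in the flat metric of $\omega_{\ii T}$. Its area form is $\dd A=T\,\dd x\wedge\dd y$, and $C_i$ has circumference $c_i$ and height $Th_i$. Let $r_\sigma$ be the function equal to $r_{\sigma,i}$ on $C_i$.

The period of $\omega^\sigma_{\ii T}$ along a closed horizontal geodesic in $C_i$ is $\sigma(c_i)$. So $s_\sigma-r_\sigma$ has mean zero on each such geodesic, and
\[
\im\varphi_\sigma(\ii T)=\int_X|s_\sigma|^2\,\dd A=\kappa_\sigma T+\int_X|s_\sigma-r_\sigma|^2\,\dd A .
\]
By Lemma~\ref{lem:phi},
\begin{equation}\label{eq:L2}
\int_X|s_\sigma-r_\sigma|^2\,\dd A=O(1).
\end{equation}

For $t=1,2$, let $U_t$ be the open $t$-neighbourhood of the union of the horizontal saddle connections. For large $T$, these are flat surfaces that do not depend on $T$. By \eqref{eq:L2}, the holomorphic forms $\omega^\sigma_{\ii T}$ have bounded $L^2$-norm on $U_2$, so they are uniformly bounded on its compact subsets. They also vanish to order at least $j_0-1$ at $P$, with $j_0$ as in Section~\ref{sec:eigenforms}. By the Schwarz lemma, the estimate $s_\sigma=O(\varrho^{\,e_\sigma(P)-1})$ holds near $P$ uniformly in $T$, where $\varrho$ is now the distance in $U_1$. By admissibility, the integral of $|s_{\sigma_1}\cdots s_{\sigma_k}|\,\dd A$ over $U_1$ is bounded.

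Every point outside $U_1$ is the centre of an embedded disc of fixed radius inside one cylinder. On this disc $s_\sigma-r_\sigma$ is holomorphic, so \eqref{eq:L2} shows that $s_\sigma$ is uniformly bounded on $X\setminus U_1$. There we have
\[
|s_{\sigma_1}\cdots s_{\sigma_k}-r_{\sigma_1}\cdots r_{\sigma_k}|\le\mathrm{const}\cdot\sum_j|s_{\sigma_j}-r_{\sigma_j}|,
\]
and the integral of the right-hand side is $O(\sqrt T)$ by \eqref{eq:L2} and the Cauchy--Schwarz inequality. Altogether,
\[
T\,M_{\bs}(\ii T)=T\sum_ia_i\,r_{\sigma_1,i}\cdots r_{\sigma_k,i}+O(\sqrt T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cusp}]
Evaluate the constant function $I_{\bs}$ at $\ii T$ and let $T\to\infty$. By Lemmas~\ref{lem:phi} and~\ref{lem:limit} and by \eqref{eq:x}, the limit is $m_{\bs}^2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:identity}]
Let $(X,\omega)$ be normalised and $\bs$ admissible. Any periodic direction can be made horizontal by an element of $\SL_2(K)$. This changes neither the exponents $e_\sigma(P)$ nor, by Proposition~\ref{prop:constant}, the constant $I_{\bs}$. So Proposition~\ref{prop:cusp} gives $m_{\bs}^2=I_{\bs}$ for every periodic direction. This is Theorem~\ref{thm:main}, and also the formula of Theorem~\ref{thm:identity}.

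If $m_{\bs}\ne0$, then $\varphi'_{\sigma_1}\cdots\varphi'_{\sigma_k}$ is the square of the holomorphic function $M_{\bs}/m_{\bs}$, and all its zeros have even order.
\end{proof}

\subsection*{Large exponents}
The \emph{distribution of $x_\sigma$} in a periodic direction is the probability measure on $\R$ that gives mass $a_i$ to $x_\sigma(C_i)$. It is defined up to the reflection $t\mapsto-t$. By \eqref{eq:x}, cylinders with commensurable circumferences contribute to the same atom.

\begin{cor}\label{cor:rigid}
Suppose that $\lambda_\sigma>1-1/n$ and that, in some periodic direction, the circumferences fall into at most $n$ commensurability classes. Then the distribution of $x_\sigma$ is the same in all periodic directions.
\end{cor}

\begin{proof}
Write $M_k$ and $m_k$ for the quantities attached to $k$ copies of $\sigma$. These tuples are admissible for $k\le2n$. If $j,k\le2n$ and $j+k$ is even, then $M_jM_k/(\varphi_\sigma')^{(j+k)/2}$ has constant square and is therefore constant. By the transformation rules in the proof of Proposition~\ref{prop:constant}, it is invariant under $\SL_2(K)$. As above, it equals $m_jm_k$ in every periodic direction.

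Let $\mu$ be the distribution in the given direction and $\mu'$ the one in any other. Since $m_0=1$, their even moments of order at most $2n$ agree, and their odd ones agree up to a common sign. After reflecting $\mu'$ we may assume that they all agree. Let $Q$ be the monic polynomial whose roots are the atoms of $\mu$. It has degree at most $n$, so $\int Q^2\,\dd\mu'=\int Q^2\,\dd\mu=0$. Thus $\mu'$ is supported on the atoms of $\mu$, and Lagrange interpolation shows that the masses coincide.
\end{proof}

\begin{cor}\label{cor:quadric}
Suppose that $[K:\Q]=g$ and $\lambda_\sigma+\lambda_\rho>1$. On a disc in $\HH$ where no $\varphi_\nu'$ vanishes, choose square roots and put $\eta_\nu=\omega_\tau^\nu/\sqrt{\varphi'_\nu(\tau)}$ for each embedding $\nu$, with $\eta_{\mathrm{id}}=\omega_\tau$. Then
\[
\eta_\sigma\,\eta_\rho=\eta_{\mathrm{id}}\sum_\nu\gamma_\nu\,\eta_\nu
\]
with constants $\gamma_\nu=\pm m_{(\sigma,\rho,\nu)}$. In these coordinates, the canonical images of the curves $X_\tau$ therefore satisfy one and the same quadratic relation.
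\end{cor}

\begin{proof}
By Lemma~\ref{lem:order}, $e_\sigma(P)+e_\rho(P)>1$ at every zero. This means that $s_\sigma s_\rho\,\omega_\tau$ is holomorphic on $X_\tau$, and it implies that every triple $(\sigma,\rho,\nu)$ is admissible. The $g$ eigenforms are a basis of the holomorphic $1$-forms, so $s_\sigma s_\rho=\sum_\nu f_\nu(\tau)\,s_\nu$. Multiplying by $s_\nu$ and integrating gives $f_\nu=M_{(\sigma,\rho,\nu)}/\varphi_\nu'$, by Remark~\ref{rem:pairs}. Now apply Propositions~\ref{prop:constant} and~\ref{prop:cusp}.
\end{proof}

\section{Infinite families}\label{sec:finite}

In this section we prove the following statement, which implies Theorem~\ref{thm:finite} by Lemma~\ref{lem:order}.

\begin{theorem}\label{thm:finitelong}
For every $g$, only finitely many Teichm\"uller curves in $\M_g$ have an embedding $\sigma\ne\mathrm{id}$ such that $e_\sigma(P)>1/3$ at every zero $P$.
\end{theorem}

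We first recall the facts about orbit closures that we need. An \emph{affine invariant submanifold} $\N$ of a stratum is an immersed submanifold that is given in period coordinates by a subspace $T\N\subset H^1(X,\Sigma;\C)$ defined over $\R$. The image of $T\N$ in $H^1(X,\C)$ has even dimension, equal to twice the \emph{rank} of $\N$. Teichm\"uller curves correspond to the two-dimensional ones, that is, to closed $\GL_2^+(\R)$-orbits. Two cylinders on a surface in $\N$ are \emph{$\N$-parallel} if their core curves define proportional linear forms on $T\N$. Such cylinders are parallel, and they stay parallel on all nearby surfaces in $\N$.

\begin{enumerate}
\item[(A)] Every closed $\GL_2^+(\R)$-invariant subset of a stratum is a finite union of affine invariant submanifolds \cite{EMM}.
\item[(B)] In each genus, all but finitely many closed orbits have trace field of degree at most two. All but finitely many of those with quadratic trace field have codimension two in one of finitely many affine invariant submanifolds of rank two defined over $\Q$ \cite[Theorem~1.5]{EFW}.
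\item[(C)] Let $\CC$ be a full class of $\N$-parallel horizontal cylinders, with heights $h_i$ and core curves $\gamma_i$. Stretching all cylinders of $\CC$ vertically by a common factor gives a path in $\N$. Moreover, $T\N$ contains the cocycle $t_\CC=\sum_{C_i\in\CC}h_i\gamma_i^*$, where $\gamma_i^*$ denotes intersection with $\gamma_i$ \cite{Wr}.
\end{enumerate}

For the next two lemmas, let $\N$ have dimension four and rank two, and be defined over $\Q$. Then $T\N$ injects into $H^1(X,\C)$.

\begin{lemma}\label{lem:twoclasses}
Let $(X,\omega)\in\N$ be a Veech surface with quadratic trace field, and let $\sigma\neq\mathrm{id}$. In every periodic direction there are exactly two classes of $\N$-parallel cylinders. If they occupy the fractions $a$ and $1-a$ of the area, then
\[
m_{(\sigma,\sigma,\sigma)}^2=\frac1{a(1-a)}-4 .
\]
\end{lemma}

\begin{proof}
We may assume that the surface is normalised and the direction horizontal. The image of $T\N$ in $H^1(X,\C)$ is defined over $\Q$ and contains $\alpha$ and $\beta$. So it has the basis $\alpha,\beta,\alpha^\sigma,\beta^\sigma$. On this basis, the core curve of $C_i$ takes the values $c_i,0,\sigma(c_i),0$. Two horizontal cylinders are therefore $\N$-parallel if and only if $x_\sigma$ takes the same value on them.

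By \eqref{eq:meanvar}, there are at least two classes. Hence the elements of $T\N$ that vanish on all horizontal core curves form a space of dimension two. By (C), this space contains the cocycles $t_\CC$ of all the classes, and these are linearly independent in relative cohomology. So there are exactly two classes.

Again by \eqref{eq:meanvar}, the two values of $x_\sigma$ are $\sqrt{(1-a)/a}$ and $-\sqrt{a/(1-a)}$, up to a common sign. The third moment is $\pm(1-2a)/\sqrt{a(1-a)}$.
\end{proof}

\begin{lemma}\label{lem:open}
Suppose that $\N$ contains a Veech surface with quadratic trace field, and let $0<a<1$ and $\varepsilon>0$. There is a non-empty open set in $\N$ on which every surface has a full class of $\N$-parallel cylinders whose area fraction differs from $a$ by less than $\varepsilon$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:twoclasses}, some surface in $\N$ is the union of two classes $\CC$ and $\DD$ of horizontal cylinders. Stretching $\CC$, we obtain by (C) a surface $Y\in\N$ on which their area fractions are $a$ and $1-a$. Fix the cocycle $t_\DD\in T\N$ at $Y$.

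On a nearby surface $Y'\in\N$, the cylinders of $\CC$ and of $\DD$ persist with nearly the same areas. Let $\CC'$ be the full class on $Y'$ that contains $\CC$, and let $C\in\CC'$. The core curves of $\CC$ vanish on $t_\DD$, and hence so does the core curve of $C$. The cylinders of $\DD$ are parallel and consistently oriented, so all their intersections with $C$ have the same sign. Thus the core curve of $C$ crosses none of them. Since $C$ is not $\N$-parallel to them, it is not one of them either, and so it is disjoint from all of them.

Consequently, the area fraction of $\CC'$ is at least that of $\CC$ and at most one minus that of $\DD$. Both bounds tend to $a$ as $Y'\to Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finitelong}]
Suppose that there are infinitely many such curves. By (B), infinitely many of the corresponding closed orbits have quadratic trace field and lie in one $\N$ of dimension four and rank two, defined over $\Q$.

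The union of any infinite set of these orbits is dense in $\N$. Indeed, by (A) its closure contains an affine invariant submanifold of dimension at least three. The tangent space of this submanifold injects into absolute cohomology, so its dimension is even, and it equals $\N$. Hence every non-empty open subset of $\N$ meets all but finitely many of the orbits.

Apply this to the open sets of Lemma~\ref{lem:open} for $a=1/2$ and $a=1/4$, with $\varepsilon=1/10$. We find a single orbit with two periodic directions, one with a class of area fraction in $(0.4,0.6)$ and one with a class of area fraction in $(0.15,0.35)$. By Lemma~\ref{lem:twoclasses}, the two values of $m_{(\sigma,\sigma,\sigma)}^2$ are different. But $(\sigma,\sigma,\sigma)$ is admissible by hypothesis, so by Propositions~\ref{prop:constant} and~\ref{prop:cusp} they are equal. This is a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

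As before, $m_k$ denotes the moment attached to $k$ copies of $\sigma$.

\medskip

\noindent\textbf{Example 1} (Regular polygons).
Let $p=2g+1\ge5$ be prime and glue opposite sides of the regular $2p$-gon. This is a Veech surface of genus $g$ with trace field $\Q(\cos(2\pi/p))$ and two cusps \cite{Ve}. They are represented by the direction of a side and by the direction perpendicular to a long diagonal.

The lines through the vertices cut the polygon into strips whose height and mean width are proportional to $\sin(\psi/2)$. Here $\psi\in(0,2\pi)$ runs through the solutions of $e^{\ii p\psi}=1$ in the first direction and of $e^{\ii p\psi}=-1$ in the second. The strips belonging to $\psi$ and $2\pi-\psi$ make up one cylinder.

Let $\sigma$ send $\cos(2\pi/p)$ to $\cos(6\pi/p)$. Its Lyapunov exponent is $\lambda_\sigma=1-1/g$, see \cite{BoM}, so Theorem~\ref{thm:main} applies for $k<2g$. Up to a common sign,
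\[
x_\sigma=\frac{\sin(3\psi/2)}{\sin(\psi/2)}=1+2\cos\psi,
\qquad
m_k=\frac1p\sum_{\psi}(1-\cos\psi)(1+2\cos\psi)^k .
\]
The summand is a trigonometric polynomial of degree $k+1$. Let $R_k$ be its constant term. For $k<2g$ we get $m_k=R_k$ in both directions, as predicted. For $k=2g$ the terms $e^{\pm\ii p\psi}$ contribute, and the two moments are $R_{2g}-1$ and $R_{2g}+1$. The range in Theorem~\ref{thm:main} is therefore sharp.

For the decagon, the two directions have two and three cylinders. Both have $m_3=1$, while $m_4$ equals $2$ and $4$, respectively.

\medskip

\noindent\textbf{Example 2} (Weierstra\ss{} and Prym curves).
On the Weierstra\ss{} curve $W_D$ of non-square discriminant $D$ we have $\lambda_\sigma=1/3$, so $k=3$ is the borderline case. By \cite{Mc05}, the cusps come from solutions of $D=e^2+4bc$ with $b,c>0$ and $c+e<b$. The two cylinders of such a cusp have areas $\frac12(1\pm e/\sqrt D)$, and so
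\[
m_3^2=\frac{4e^2}{D-e^2}\,.
\]
On the connected curve $W_{13}$, the solutions $(b,c,e)=(3,1,1)$ and $(1,1,-3)$ give $m_3^2=1/3$ and $m_3^2=9$. Thus the third moment is not conserved. The proof of Theorem~\ref{thm:finitelong} shows that it also varies on all but finitely many non-arithmetic Prym-Teichm\"uller curves in genus three and four.

\medskip

\noindent\textbf{Example 3} (Two simple zeros).
Consider a non-arithmetic Veech surface of genus two with two simple zeros, and a direction with three cylinders, of circumferences $c_1$, $c_2$ and $c_3=c_1+c_2$. The numbers $r_i=\sigma(c_i)/c_i$ are distinct and non-zero. Real multiplication gives the single equation $\sum a_ir_i=0$. Together with $\sum a_i=1$, it leaves one free parameter for the areas, namely $\kappa=\sum a_ir_i^2$. Expanding $\sum_ia_i(r_i-r_1)(r_i-r_2)(r_i-r_3)=0$, we find
\[
m_3^2=\frac{\bigl((r_1+r_2+r_3)\,\kappa+r_1r_2r_3\bigr)^2}{\kappa^3}\,.
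\]
By Theorem~\ref{thm:main}, the left-hand side can be read off from any other periodic direction. Once it is known, the circumferences leave at most three possibilities for the areas, and at most one if $\varphi_\sigma'$ has a zero of odd order.

\end{document}
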